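\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\q}{\quad}
\newcommand{\nin}{\noindent}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\al}{\alpha}
\newcommand{\alt}{\widetilde{\alpha}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\dd}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\D}{{\mathcal D}}
\newcommand{\De}{\Delta}
\newcommand{\I}{{\mathcal I}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\NN}{{\mathbf N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Qc}{{\mathcal Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Yt}{\widetilde{Y}}
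\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Bs}{{\rm Bs}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\into}{\hookrightarrow}
\begin{document}
\title[Monodromy criterion for smoothness]
{A monodromy criterion for smoothness\\
and the conjecture of\\ Fern\'andez de Bobadilla and Koll\'ar}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a projective morphism of complex manifolds whose canonical bundle
is relatively generated, we show that the discriminant is exactly the
ramification locus of the middle cohomology of the fibers. No
hypothesis is made on the singularities of the fibers. This gives the
purity of the discriminant, and proves the smoothness conjecture of
J.~Fern\'andez de Bobadilla and J.~Koll\'ar for Calabi-Yau fibers of
any dimension, although the conjecture was recently disproved in
general. We then prove the conjecture for families of canonically
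polarized surfaces, with the possible exception of the numerical type
$p_g=q=0$, $K^2=5$. Up to this exception, it answers a question of
M.~Corr\^ea and J.~Koll\'ar negatively in relative dimension two.
\end{abstract}
\maketitle
\bs
\centerline{\bf Introduction}
\bs\nin
Let $f:X\to S$ be a surjective projective morphism of connected complex
manifolds. Set $N=\dim X$ and $n=N-\dim S$. Let $Z\subset X$ be the
critical locus of $f$, and $\Sigma:=f(Z)$ the discriminant. On
$S\setminus\Sigma$ we have the local system
$$L:=R^nf_*\Q_X|_{S\setminus\Sigma}.$$
We say that $L$ is {\it unramified} at $s\in S$ if it extends to a local
system on a neighborhood of $s$. This holds for $s\notin\Sigma$. The
converse is false, as one sees from a curve acquiring a separating
node. Let $\Bs(f)$ be the relative base locus of the canonical bundle,
that is, the support of the cokernel of $f^*f_*\omega_X\to\omega_X$.
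Our first result says that a critical point can escape the monodromy
only by lying in this locus.

\ms\nin
{\bf Theorem~1.} {\it If $L$ is unramified at $s$, then
$Z\cap f^{-1}(s)\subset\Bs(f)$.}

\ms\nin
{\bf Corollary~1.} {\it Assume $\Bs(f)=\emptyset$, for instance
$\omega_X\cong\OO_X$. Then $f$ is smooth over $s$ if and only if $L$ is
unramified at $s$. In particular, $\Sigma$ is either empty or of pure
codimension one.}
\ms
This is a criterion of N\'eron-Ogg-Shafarevich type. The fibers may be
reducible or non-reduced, and $f$ is not assumed flat. The smoothness
of $X$ is essential: a degeneration of Calabi-Yau threefolds with
trivial monodromy need not have any smooth model [CyvS]. Purity was
known for flat families of curves [Do] and for Lagrangian fibrations
[HwOg]. The closest earlier results on the criterion concern isolated
singularities. For nodal Calabi-Yau threefolds it follows from
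Friedman's condition for smoothability [Fr], and related conditions for
other isolated singularities are found in [NaSt], [RoTh], [FrLa].
\sk
From now on in this introduction, $S$ is a disk $\De$ with coordinate
$t$, the fibers $X_t$ are connected, and $Z\subset X_0$. For $A=\Z$ or
$\Q$, one calls $f$ an {\it $A$-homology fiber bundle} if all the
$R^jf_*A_X$ are local systems on $\De$. Fern\'andez de Bobadilla and
Koll\'ar conjectured that a $\Z$-homology fiber bundle is smooth, see
[FdBK], Conjecture~3. This is true for isolated singularities, since the
Milnor number is positive. By A'Campo [AC], the vanishing cycle complex
is nonzero at every point of $Z$. Its {\it global} cohomology may
nevertheless vanish, and counterexamples were obtained in this way by
Corr\^ea, Koll\'ar, Schreieder and Wang [CoKo], [CKSW]. In the simplest
one the smooth fibers are bielliptic surfaces, so their canonical
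bundle is torsion. Theorem~1 shows that it cannot be made trivial.

\ms\nin
{\bf Corollary~2.} {\it If $f$ is a $\Z$-homology fiber bundle and
$\omega_{X_t}\cong\OO_{X_t}$ for $t\ne 0$, then $f$ is smooth.}
\ms
Over a disk we can be more precise than Theorem~1. Let $T$ be the
monodromy on $H^n(X_t,\C)$, and $\J\subset\OO_X$ the ideal generated by
the partial derivatives of $f$. For $x\in Z$, let $\alt_x$ be the
minimal exponent, i.e.\ the smallest root of $b_{f,x}(-s)/(1-s)$, where
$b_{f,x}$ is the Bernstein-Sato polynomial. Set
$\alt:=\min_{x\in Z}\alt_x$.

\ms\nin
{\bf Theorem~2.} {\it Let $\Omega\in\Gamma(X,\omega_X)$.
\sk\nin
{\rm(i)} If the periods of $\Omega/df$ are single-valued, i.e.\ if its
class in $H^n(X_t,\C)$ is $T$-invariant for every $t\ne0$, then
$\Omega\in\Gamma(X,\J\omega_X)$.
\sk\nin
{\rm(ii)} If $\Omega(x)\ne0$ at some $x\in Z$ with $\alt_x=\alt$, then
$\exp(2\pi i\alt)$ is an eigenvalue of $T$ on the image of $T-1$.}
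\ms
For isolated singularities, the local counterpart of (ii) is the
classical fact that a volume form realizes the smallest spectral
number, see [Va].
\sk
Corr\^ea and Koll\'ar [CoKo] asked for counterexamples to the conjecture
in which the fibers have ample canonical class. By Corollary~1 there is
none with $\Bs(f)=\emptyset$, in any dimension. For surfaces we can
allow base points, and even $p_g=0$.

\ms\nin
{\bf Theorem~3.} {\it Assume that $n=2$ and that $f$ is a $\Q$-homology
fiber bundle.
\sk\nin
{\rm(i)} If $\omega_X^{-1}$ is relatively ample, then $f$ is smooth.
\sk\nin
{\rm(ii)} If $\omega_X$ is relatively ample, then $f$ is smooth, unless
the smooth fibers satisfy $p_g=q=0$, $K^2=5$, and $X_0$ is an
irreducible normal crossing surface with four double curves and four
triple points.}
\ms
We have not been able to decide whether the exceptional case occurs.
The question also remains open for $n\ges3$ if $\Bs(f)\ne\emptyset$.
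Note that Theorem~3 is local on the base. The restrictions on threefolds
which are deduced in [CKSW] from [HaSc] concern compact total spaces.
\sk
The proofs rest on the strictness of the Hodge filtration on the
Gauss-Manin complex [Sai1]. Its graded pieces are Koszul complexes of
$df$. This was used by Sabbah [Sab] to prove the theorem of Barannikov
and Kontsevich, and by Popa and Schnell [PoSc] to find zeros of
one-forms. Here we follow a single top-degree form through all the
graded pieces. Set $\Qc:={\rm Coker}(\Theta_X\to f^*\Theta_S)$. This
sheaf has support $Z$. For $S$ of any dimension we get the following,
where $[\Omega]$ is the class of $\Omega$ in the Gauss-Manin system, see
(1.1).

\ms\nin
{\bf Proposition~1.} {\it Let $\Omega\in(f_*\omega_X)_s$. If
$\D_{S,s}[\Omega]$ is finite over $\OO_{S,s}$, then the morphism
$$\Omega\otimes:\Sym^p\Qc\to\omega_X\otimes\Sym^p\Qc$$
vanishes near $f^{-1}(s)$ for $p\gg0$.}
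\ms
Returning to the disk, write $\alt=p+\al$ with $p\in\NN$ and
$\al\in[0,1)$. Let $\M^N$ be the middle Gauss-Manin system, and $V$ its
Kashiwara-Malgrange filtration.

\ms\nin
{\bf Proposition~2.} {\it There is a closed subspace $W\subset X$ with
support $\{x\in Z\mid\alt_x=\alt\}$, together with an injection
$$H^0(W,\omega_X\otimes\OO_W)\into\Gr_V^{\al}\M^N$$
which sends $\Omega|_W$ to the class of $\dt^p[\Omega]$ for any
$\Omega\in\Gamma(X,\omega_X)$. If $\alt<1$, then $W$ is defined by the
multiplier ideal of $\alt X_0$.}
\ms
For a $\Q$-homology fiber bundle, the Koszul complex of $df$ has no
global cohomology. (For a similar use of Koszul complexes of one-forms,
see [Sch], [HaSc].) We apply Riemann-Roch to a union of log canonical
centers and to a first-order thickening of it, and get the main step
toward Theorem~3.

\ms\nin
{\bf Proposition~3.} {\it Under the hypotheses of Theorem~$3${\rm(ii)},
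assume $Z\ne\emptyset$. Then $X_0$ is a reduced irreducible surface with
normal crossings. Each double curve $C$ is rational, satisfies
$K_X\cdot C=1$, and has exactly three branches at triple points.}
\ms
Section~1 contains the facts on Gauss-Manin complexes that we need, and
the proofs of Proposition~1, Theorem~1 and its corollaries. Section~2
deals with the filtration $V$, Proposition~2 and Theorem~2. Section~3 is
devoted to Proposition~3 and Theorem~3.

\ms\nin
{\bf Notation.} We write $\chi$ for the Euler characteristic of a
coherent sheaf, and $e$ for the topological one. Normal crossings are
meant in the local analytic sense. The base $S$ is shrunk around the
given point whenever convenient.

\bs\bs
\centerline{\bf 1. Gauss-Manin complexes and top-degree forms}
\bs\nin
We first state Saito's theorem in the form used below. Proposition~1,
Theorem~1 and the two corollaries are then deduced from it.

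\ms\nin
{\bf 1.1.~Gauss-Manin complexes.}
Let $S$ be a polydisk with coordinates $t_1,\dots,t_r$. Set
$f_i=f^*t_i$ and $\dd_i=\dd/\dd t_i$. The direct image of $\OO_X$ by the
graph embedding is $\B_f=\OO_X[\dd_1,\dots,\dd_r]$. Its relative de Rham
complex $\K^{\bullet}$ is given by
$$\K^j=\Omega_X^j[\dd_1,\dots,\dd_r],\q
d(\eta\,\dd^{\nu})=d\eta\,\dd^{\nu}-
\textstyle\sum_i\,df_i\wedge\eta\,\dd_i\dd^{\nu}.$$
It has the Hodge filtration
$$F_p\K^j=\textstyle\bigoplus_{|\nu|\les p+j-N}\,\Omega_X^j\,\dd^{\nu}.$$
The Gauss-Manin systems are the left $\D_S$-modules
$\M^j:=R^jf_*\K^{\bullet}$. They are regular holonomic, and $\M^j$
corresponds to the perverse cohomology of $\R f_*\C_X[N]$ in degree
$j-N$. A section $\Omega$ of $f_*\omega_X$ defines a class $[\Omega]$ in
$\M^N$, and $\dd^{\nu}[\Omega]$ is represented by $\Omega\,\dd^{\nu}$.
\sk
We use two assertions from [Sai1], 5.3.1 and 5.4.3. The first is
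strictness: the morphisms $R^jf_*F_p\K^{\bullet}\to\M^j$ are injective,
and their images form a good filtration $F$. Hence
$$\Gr^F_p\M^j=R^jf_*\Gr^F_p\K^{\bullet}.
\leqno(1.1.1)$$
The second is the decomposition by strict support, which gives
$$(\M^N,F)=(\V,F)\oplus(\T,F).
\leqno(1.1.2)$$
Here $\V$ corresponds to the intersection complex of $L\otimes\C$, and
$\T$ is supported in $\Sigma$.
\sk
Since $F_0\K^{\bullet}=\omega_X[-N]$, we have $F_0\M^N=f_*\omega_X$.
This sheaf is torsion-free. So $F_0\T=0$, and
$$[\Omega]\in\V\q\hbox{for any}\,\,\,\Omega\in f_*\omega_X.
\leqno(1.1.3)$$

\ms\nin
{\bf 1.2.~Proof of Proposition~1.}
The complex $\Gr^F_p\K^{\bullet}$ is $\OO_X$-linear and vanishes in
degrees $>N$. Identify $\Omega_X^{N-1}$ with $\omega_X\otimes\Theta_X$.
Up to sign, the last differential is then the morphism
$$\omega_X\otimes\Theta_X\otimes\Sym^{p-1}f^*\Theta_S\to
\omega_X\otimes\Sym^pf^*\Theta_S$$
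induced by $df$. Its cokernel is $\omega_X\otimes\Sym^p\Qc$. By (1.1.1)
we obtain a morphism
$$\Gr^F_p\M^N\to f_*(\omega_X\otimes\Sym^p\Qc).
\leqno(1.2.1)$$
For $|\nu|=p$, it sends the class of $\dd^{\nu}[\Omega]$ to
$\Omega\otimes\dd^{\nu}$.
\sk
If $\D_{S,s}[\Omega]$ is finite over $\OO_{S,s}$, it is contained in
$F_{p_0}\M^N_s$ for some $p_0$. For $|\nu|=p>p_0$ the class of
$\dd^{\nu}[\Omega]$ in $\Gr^F_p\M^N_s$ is therefore zero. Applying
(1.2.1), we get $\Omega\otimes\dd^{\nu}=0$ near $f^{-1}(s)$. The
$\dd^{\nu}$ generate $\Sym^p\Qc$, and Proposition~1 follows.

\ms\nin
{\bf 1.3.~Proof of Theorem~1.}
If $L$ extends to a local system near $s$, its intersection complex is
this local system up to a shift. So $\V_s$ is finite over $\OO_{S,s}$.
By (1.1.3), Proposition~1 applies to every $\Omega\in(f_*\omega_X)_s$.
\sk
Let $x\in f^{-1}(s)\setminus\Bs(f)$, and choose $\Omega$ with
$\Omega(x)\ne0$. Then $(\Sym^p\Qc)_x=0$ for $p\gg0$. Symmetric powers
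commute with passage to the fiber at $x$, so the fiber of $\Qc$ at $x$
is zero. This means $x\notin Z$, as asserted.

\ms\nin
{\bf 1.4.~Proof of Corollaries~1 and 2.}
The equivalence in Corollary~1 is immediate from Theorem~1. Suppose that
$\Sigma$ has an irreducible component of codimension $\ges2$, and take a
point $s$ of it lying on no other component. The complement of $\Sigma$
in a small ball around $s$ is simply connected. So $L$ is unramified at
$s$, which contradicts $s\in\Sigma$.
\sk
For Corollary~2, write $X_0=\sum_ia_iY_i$ with $Y_i$ the irreducible
components. The specialization morphism
$$H_{2n}(X_t,\Z)\to H_{2n}(X_0,\Z)=\textstyle\bigoplus_i\,\Z\,[Y_i]
\leqno(1.4.1)$$
sends $[X_t]$ to $\sum_ia_i[Y_i]$. It is bijective by hypothesis, so
$X_0$ is irreducible and reduced. The sheaf $f_*\omega_X$ is free of rank
one. Let $\Omega$ be a generator. It does not vanish identically on any
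fiber, since the fibers are reduced and irreducible. As $\omega_{X_t}$
is trivial, $\Omega$ has no zero on $X_t$ for $t\ne0$. Its divisor is
thus a multiple of $X_0$, and must be zero. Since $T=1$, Corollary~1
shows that $f$ is smooth.

\ms\nin
{\bf Remarks~1.5.}~(i) In Corollary~1 it is not enough that some power of
$\omega_X$ be relatively generated. An elliptic fibration with a multiple
fiber whose reduction is smooth has trivial local monodromy. Purity also
fails without a hypothesis on $\Bs(f)$: take a smooth family over a
surface and blow up a point of the total space.
\sk
(ii) Theorem~1 also says something about singular total spaces. Let
$X'\to\De$ be projective and smooth over $\De\setminus\{0\}$. Assume that
$X'$ has canonical singularities, $\omega_{X'}\cong\OO_{X'}$, and $T=1$.
Then every singular point of $X'_0$ is a singular point of $X'$. To see
this, apply the theorem to a projective resolution which is an
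isomorphism over the smooth locus of $X'$.

\bs\bs
\centerline{\bf 2. Periods and the minimal exponent}
\bs\nin
Here $S=\De$ and $Z\subset X_0$. We bring in the filtration $V$ in order
to prove Proposition~2 and Theorem~2.

\ms\nin
{\bf 2.1.~The filtration $V$.}
We index the filtration $V$ along $t=0$ by $\Q$ in such a way that
$\dt t-\gamma$ is nilpotent on $\Gr_V^{\gamma}$. Let $\delta\in\B_f$ be
the element $1$, and set
$F_p\B_f=\bigoplus_{k\les p}\OO_X\dt^k\delta$. For $k\in\NN$ and
$\gamma\in(0,1]$, we have
$$\dt^k\delta\in(V^{\gamma}\B_f)_x\iff\alt_x\ges k+\gamma,
\leqno(2.1.1)$$
where $\alt_x=\infty$ for $x\notin Z$, see [Sai2], [MuPo]. In particular
$\delta\in V^{>0}\B_f$.
\sk
The filtration $V$ on $\B_f$ gives one on $\K^{\bullet}$. By [Sai1],
3.3.17 and 5.3.4, it induces the filtration $V$ of $\M^j$, and the direct
image is strict for $F$ and $V$ simultaneously. Thus
$$H^j(X_0,F_p\Gr_V^{\gamma}\K^{\bullet})=F_p\Gr_V^{\gamma}\M^j.
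\leqno(2.1.2)$$

The module $\V$ is the minimal extension of a regular singular
connection. So $\V\subset\V[t^{-1}]$, and these two modules have the same
$V^{>0}$. For $\gamma\in[0,1)$, the space $\Gr_V^{\gamma}\V$ is isomorphic
to the generalized eigenspace of $T$ on ${\rm Im}(T-1)$ for the
eigenvalue $\exp(\pm2\pi i\gamma)$. The sign does not matter, because $T$
is real.

\ms\nin
{\bf 2.2.~Proof of Proposition~2.}
By (2.1.1) we have $\dt^k\delta\in V^1\B_f$ for $k<p$, and
$\dt^p\delta\in V^{\al}\B_f$. (If $\al=0$, then $p\ges1$, and the last
assertion comes from $\dt V^1\subset V^0$.) Hence
$$F_{p-1}\Gr_V^{\al}\B_f=0,\q F_p\Gr_V^{\al}\B_f=\OO_W\,\dt^p\delta,$$
for a closed subspace $W$ of $X$. Again by (2.1.1), a point $x$ lies in
$W$ exactly when $\alt_x=\alt$. It follows that
$$F_p\Gr_V^{\al}\K^{\bullet}=(\omega_X\otimes\OO_W)[-N],$$
and (2.1.2) for $j=N$ gives the desired injection.
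\sk
If $\alt<1$, then $p=0$. The ideal of $W$ is
$\{g\mid g\delta\in V^{>\alt}\B_f\}$, and this is the multiplier ideal of
$\alt X_0$ by [BuSa], Theorem~0.1. Proposition~2 is proved.

\ms\nin
{\bf 2.3.~Proof of Theorem~2.}
Outside the origin, $\V$ is the flat bundle with fibers $H^n(X_t,\C)$,
and $[\Omega]$ is the class of $\Omega/df$ up to sign. Let
$u_1,\dots,u_l$ be a basis of the single-valued flat sections. By
regularity they belong to $\V[t^{-1}]$. They span a submodule
$$\V':=\textstyle\bigoplus_i\,\OO_{\De}[t^{-1}]\,u_i\q\hbox{with}\q
\V'\cap V^{>0}\V=V^{>0}\V'=\bigoplus_i\,\OO_{\De}\,u_i.$$
We have $[\Omega]\in V^{>0}\V$ by (1.1.3) and (2.1), and the hypothesis
of (i) says that $[\Omega]\in\V'$. So $[\Omega]$ lies in
$\bigoplus_i\OO_{\De}\,u_i$, which is stable by $\dt$. Proposition~1 now
gives (i), since $\Sym^k\Qc=\OO_X/\J$ for all $k\ges1$.
\sk
Under the hypothesis of (ii) we have $\Omega|_W\ne0$. By Proposition~2
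and (1.1.3), the class of $\dt^p[\Omega]$ is a nonzero element of
$\Gr_V^{\al}\V$. The description of this space in (2.1) yields (ii).

\bs\bs
\centerline{\bf 3. Families of surfaces}
\bs\nin
Throughout this section $f:X\to\De$ is a $\Q$-homology fiber bundle with
$n=2$ and $Z\ne\emptyset$, and either $\omega_X$ or $\omega_X^{-1}$ is
relatively ample. We set $Y:=X_0$. After two general constraints, we
prove Proposition~3 and then Theorem~3.

\ms\nin
{\bf 3.1.~Euler characteristic of the critical locus.}
The Lefschetz number of the local monodromy is $1$ at the points of
$Y\setminus Z$, and $0$ at those of $Z$ by [AC]. So the Lefschetz number
of the monodromy of $X_t$ is $e(Y\setminus Z)$. By hypothesis this
monodromy is trivial on cohomology, and $e(X_t)=e(Y)$. We get
$$e(Z)=0.
\leqno(3.1.1)$$
By (1.4.1) tensored with $\Q$, the fiber $Y$ is irreducible. If it were
not reduced, we would have $Z=Y$ as sets, hence $e(X_t)=0$. But $e$ is
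positive for del Pezzo surfaces and for surfaces of general type. Thus
$Y$ is reduced, and $\dim Z\les1$.

\ms\nin
{\bf 3.2.~Acyclicity of the Jacobian module.}
The cohomology sheaves of $\R f_*\C_X$ are local systems, so every $\M^j$
is coherent over $\OO_{\De}$. Hence $\Gr^F_p\M^j=0$ for $p\gg0$. For
$p\ges N$, the complex $\Gr^F_p\K^{\bullet}$ is the Koszul complex
$(\Omega_X^{\bullet},-df\wedge)$. By (1.1.1), its hypercohomology along
$Y$ vanishes.
\sk
The cohomology sheaves of the Koszul complex are supported on $Z$. They
therefore have cohomology only in degrees $0$ and $1$, and the
hypercohomology spectral sequence degenerates at $E_2$. Taking the top
cohomology sheaf, we find
$$H^i(X,\omega_X\otimes\OO_X/\J)=0\q\hbox{for all}\,\,\,i.
\leqno(3.2.1)$$
In particular $\OO_X/\J$ has no nonzero subsheaf of finite length, and
$Z$ has no isolated point. Moreover $H^1$ vanishes for every coherent
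quotient of $\omega_X\otimes\OO_X/\J$, so that
$$\chi(\omega_X\otimes\OO_X/\I')\ges0\q
\hbox{for any coherent ideal}\,\,\,\I'\supset\J.
\leqno(3.2.2)$$

\ms\nin
{\bf 3.3.~Proof of Theorem~3(i).}
Let $Z'$ be a connected component of $Z$ with its reduced structure. By
(3.2.2) we have $K_X\cdot Z'+1-p_a(Z')\ges0$. If $-K_X$ is relatively
ample, this forces $K_X\cdot Z'=-1$ and $p_a(Z')=0$, so $Z'\cong\PP^1$.
Then $e(Z)>0$, contrary to (3.1.1).
\sk
In the rest of the section $\omega_X$ is relatively ample.

\ms\nin
{\bf 3.4.~Log canonical centers.}
Let $c=\min(\alt,1)$ be the log canonical threshold of $(X,Y)$. We define
a subspace $\Gamma\subset X$ as follows.
\sk
If $c<1$, let $\Gamma$ be the subspace $W$ of Proposition~2. It is the
non-klt locus of the log canonical pair $(X,cY)$, and is reduced. As
$\M^N$ is a connection without singularity, $\Gr_V^c\M^N=0$.
\sk
If $c=1$, let $\Gamma$ be defined by $\J$. Since $(X,Y)$ is log
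canonical, $f$ has the form $xy$ at a general point of each curve in $Z$.
So these curves are log canonical centers, and $\Gamma$ is generically
reduced. By (3.2) it is reduced.
\sk
In both cases $\Gamma$ is a nonempty reduced union of log canonical
centers of $(X,cY)$ contained in $Z$. By Proposition~2 or (3.2.1),
$$H^0(\Gamma,\omega_X\otimes\OO_{\Gamma})=0.
\leqno(3.4.1)$$
So $\Gamma$ has pure dimension one.
\sk
The results on log canonical centers quoted below are stated for
algebraic varieties, but they apply here. Indeed, apply Artin
approximation to the arc in a Hilbert scheme defined by $f$. This makes
$Y$ a fiber of a flat projective family over a smooth algebraic curve,
with the same first infinitesimal neighborhood. The new total space is
smooth along $Y$. The analytic germs of the pair at the points of $Y$ are
unchanged, and so are the numbers $K_X\cdot C=\deg\omega_Y|_C$.
\sk
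A union of log canonical centers is seminormal. Among the centers through
a given point there is a smallest one, and it is normal at that point,
see [Am1], [Ko]. Consequently each singular point $P$ of $\Gamma$ is a
log canonical center, and the germ $(\Gamma,P)$ is a union of $b_P$
coordinate axes, with $b_P\in\{2,3\}$.
\sk
For an irreducible component $C$ of $\Gamma$, let $\iota_C:\Ct\to X$ be
its normalization and $g_C$ the genus of $\Ct$. Let $P_C\subset\Ct$ be
the set of points lying over ${\rm Sing}\,\Gamma$, and set $k_C:=|P_C|$.
We have the subadjunction inequality
$$K_X\cdot C\ges2g_C-2+k_C.
\leqno(3.4.2)$$
To verify it, take a crepant dlt model of $(X,cY)$, and a stratum $G$ of
it which is minimal among those mapping onto $C$. Let $G\to C'\to\Ct$ be
the Stein factorization, and $l$ the degree of $C'\to\Ct$. Adjunction
gives a dlt pair $(G,B_G)$ with $B_G\ges0$, which is klt over the generic
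point of $C'$. Its log canonical class is the pull-back of $K_X+cY$.
Every point of the preimage $P'\subset C'$ of $P_C$ is the image of a log
canonical center of $(G,B_G)$, see [Ko], 4.42. In the canonical bundle
formula for $G\to C'$, the discriminant is therefore effective with
coefficient $1$ along $P'$. The moduli part has nonnegative degree by
[Am2]. (If $G=C'$, the discriminant is $B_G$ and there is no moduli
part.) Using $Y\cdot C=0$ and the Hurwitz formula, we get
$$l\,(K_X\cdot C)\ges2g(C')-2+|P'|\ges l\,(2g_C-2+k_C),$$
which is (3.4.2).

\ms\nin
{\bf 3.5.~The shape of $\Gamma$.}
We have $b_P-1\les\frac23b_P$, with equality only for $b_P=3$. So
(3.4.1) and Riemann-Roch give
$$\aligned0\ges\chi(\omega_X\otimes\OO_{\Gamma})
&=\textstyle\sum_C\,(K_X\cdot C+1-g_C)-\sum_P\,(b_P-1)\\
&\ges\textstyle\sum_C\,\bigl(K_X\cdot C+1-g_C-\frac23k_C\bigr).
\endaligned$$
By (3.4.2), the term indexed by $C$ in the last sum is at least
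$g_C-1+\frac13k_C$. This is positive unless $(g_C,k_C)=(1,0)$, or $g_C=0$
and $k_C\les3$. In these remaining cases we use $K_X\cdot C\ges1$. The
term is then again positive, except when $g_C=0$, $k_C=3$ and
$K_X\cdot C=1$, where it is zero. All the inequalities must thus be
equalities, and
$$g_C=0,\q k_C=3,\q K_X\cdot C=1,\q b_P=3,\q
\chi(\omega_X\otimes\OO_{\Gamma})=0,
\leqno(3.5.1)$$
for all $C$ and $P$.
\sk
Each $\iota_C$ is an immersion. Its conormal bundle $E_C$ has rank $2$,
and
$$\deg E_C=K_X\cdot C+2=3.$$
Since $f$ vanishes to order at least two along every branch of $\Gamma$,
it has a Hessian $h_C\in H^0(\Ct,\Sym^2E_C)$. Let $r_C\in\{0,1,2\}$ be its
generic corank.
\sk
At a singular point $P$, choose coordinates $x,y,z$ whose axes form
$\Gamma$. The ideal $\I$ of $\Gamma$ is generated by $xy,yz,zx$, and $f$
belongs to $(x,y)^2\cap(y,z)^2\cap(z,x)^2$. So there are holomorphic
functions $a,a_1,a_2,a_3$ with
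$$f=a\,xyz+a_1\,y^2z^2+a_2\,z^2x^2+a_3\,x^2y^2.
\leqno(3.5.2)$$
Along the $x$-axis the Hessian is the following quadratic form in $y,z$,
whose coefficients are evaluated at $(x,0,0)$:
$$a\,x\cdot yz+a_2\,x^2\cdot z^2+a_3\,x^2\cdot y^2.
\leqno(3.5.3)$$
If $a(P)\ne0$, its discriminant vanishes to order exactly two at $P$, and
$r_C=0$. If $a(P)=0$, the form itself vanishes to order at least two.

\ms\nin
{\bf 3.6.~Proof of Proposition~3.}
We first show $c=1$. Assume $c<1$. A curve along which $f$ is generically
of the form $xy$ is not a log canonical center of $(X,cY)$. So
$r_C\ges1$ for all $C$, and $a(P)=0$ for all $P$.
\sk
Let $E'_C\subset E_C$ be the saturation of the image of
$h_C:E_C^{\vee}\to E_C$, and set
$$R_C:=(E_C/E'_C)(-P_C).$$
This is a vector bundle of rank $r_C$ on $\Ct\cong\PP^1$. For $g\in\I$,
the restriction of $dg$ to $\Ct$ is a section of $E_C$. It vanishes on
$P_C$, as one checks on the generators $xy,yz,zx$. We thus have an
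$\OO_X$-linear morphism
$$\psi:\I\to\textstyle\bigoplus_C\,(\iota_C)_*R_C,$$
which is surjective outside ${\rm Sing}\,\Gamma$. Let $\I'$ be its kernel.
For a vector field $\xi$, the restriction of $d(\xi f)$ to $\Ct$ lies in
the image of $h_C$. Hence $\I'\supset\J$.
\sk
At a singular point $P$, the ideal $\I$ has three generators. The minimal
number of generators of the target of $\psi$ is the sum of the $r_C$ over
the three branches at $P$. So the length of the cokernel at $P$ is at
least the sum of the $r_C-1$ over these branches. Since $k_C=3$, we get
$$\chi(\omega_X\otimes\I/\I')\les\textstyle\sum_C\,
\bigl(\chi(\iota_C^*\omega_X\otimes R_C)-3(r_C-1)\bigr)
=\sum_C\,(\deg R_C+3-r_C).$$
If $r_C=2$, then $\deg R_C=3-6=-3$. If $r_C=1$, then $h_C$ is a nonzero
section of $(E'_C)^{\otimes2}$ vanishing to order at least two at the
three points of $P_C$. So $\deg E'_C\ges3$, and $\deg R_C\les-3$. Every
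term of the sum is therefore negative. Together with the last equality in
(3.5.1), this gives
$$\chi(\omega_X\otimes\OO_X/\I')<0,$$
contradicting (3.2.2).
\sk
Thus $c=1$ and $\Gamma=Z$. Since $(X,Y)$ is log canonical, $f$ has
multiplicity at most three, and $a(P)\ne0$ in (3.5.2). The discriminant
of $h_C$ is a section of $(\det E_C)^{\otimes2}$, which has degree six. It
has three double zeros on $P_C$, and so has no other zero. By the Morse
lemma with parameters, $f$ has the form $xy$ at every smooth point of
$Z$.
\sk
At a singular point $P$, we look for a unit $u$ such that
$$f=u\,(x+u^{-1}a_1yz)(y+u^{-1}a_2zx)(z+u^{-1}a_3xy).$$
By (3.5.2) this amounts to
$$u+u^{-1}(a_2a_3x^2+a_3a_1y^2+a_1a_2z^2)+u^{-2}a_1a_2a_3\,xyz=a,$$
and the implicit function theorem provides a solution with $u(P)=a(P)$.
So $Y$ has normal crossings at $P$ too. The other assertions of
Proposition~3 are contained in (3.1) and (3.5.1).

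\ms\nin
{\bf 3.7.~Proof of Theorem~3(ii).}
Let $m\ges1$ be the number of double curves of $Y$. By Proposition~3 it is
also the number of triple points. Let $\nu:\Yt\to Y$ be the
normalization. Then $\Yt$ is a connected smooth projective surface, and
$D:=\nu^{-1}(Z)$ is a nodal curve. Set
$$H:=\nu^*K_X=K_{\Yt}+D,\q v:=H^2=K_{X_t}^2.$$
The divisor $H$ is ample.
\sk
The two sheets of $Y$ along a double curve $C$ define an \'etale double
cover of $\Ct\cong\PP^1$, which is necessarily trivial. So two components
$A,A'$ of $D$ lie over $C$, and each is an immersed $\PP^1$. Let
$d_A,d_{A'}$ be the degrees of the normal bundles of these immersions. The
direct sum of the two bundles is $E_C^{\vee}$, so $d_A+d_{A'}=-3$. We also
have $H\cdot A=1$ and $D\cdot A=d_A+3$. Summing over the $2m$ components,
we find
$$H\cdot D=2m,\q D^2=3m,\q K_{\Yt}^2=v-m.
\leqno(3.7.1)$$
The Hodge index theorem gives $3mv\les4m^2$. Equality would make $D$
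numerically equivalent to $\frac32H$, which is impossible because
$H\cdot A=1$. Hence
$$3v<4m.
\leqno(3.7.2)$$

In particular $K_{\Yt}\cdot H=v-2m<0$, and $\Yt$ is birationally ruled.
If it were irregular, the rational curves forming $D$ would lie in fibers
of the Albanese map, contrary to $D^2>0$. So $\Yt$ is rational. Consider
the exact sequence
$$0\to\nu_*\omega_{\Yt}\to\omega_Y\to\omega_X\otimes\OO_Z\to0.$$
Its last term is acyclic by (3.2.1). We get $H^0(Y,\omega_Y)=0$ and
$\chi(\omega_Y)=1$. By semicontinuity and flatness, the smooth fibers
have $p_g=q=0$.
\sk
By the Bogomolov-Miyaoka-Yau inequality $v\les9$, and in case of equality
the smooth fibers are ball quotients [Ya]. They are then rigid [CaVe], and
hence isomorphic to each other. But $f$ is a family of stable surfaces by
Proposition~3. The uniqueness of stable limits [KSB] would force $Y$ to be
smooth. Therefore $v\les8$.
\sk
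Next, $K_{\Yt}+H$ is nef. Otherwise the cone theorem gives a
$K_{\Yt}$-negative extremal ray on which it is negative. Since $H$ is
ample, this ray is not spanned by a $(-1)$-curve. So $\Yt$ would be
$\PP^2$ or a Hirzebruch surface, whereas $K_{\Yt}^2=v-m\les7$. We deduce
from (3.7.1)
$$0\les(K_{\Yt}+H)^2=(2H-D)^2=4v-5m.
\leqno(3.7.3)$$
The only positive integers with $v\les8$ satisfying (3.7.2) and (3.7.3)
are $m=4$ and $v=5$. This is the exceptional case of the statement, and
Theorem~3 is established.

\ms\nin
{\bf Remark~3.8.} The configuration in Proposition~3 does occur in mixed
characteristic. The special fiber of Mumford's fake projective plane over
$\Z_2$ has this shape, with $(m,v)=(7,9)$, see [Mu]. Over $\C$, normal
crossing surfaces of the same combinatorial kind with $m=1$ were used by
Soukhanov [So] to construct surfaces with $p_g=q=0$. The argument in (3.7)
shows that such a surface cannot have ample canonical class if it is a
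fiber of a family with smooth total space. In the case $(m,v)=(4,5)$ left
open above, the uniqueness of stable limits shows that the smooth fibers
would have to vary in moduli, although the expected dimension
$10\chi(\OO)-2K^2$ of their moduli space is zero.

\end{document}
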